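\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}[thma]{Lemma}
\newtheorem{prop}[thma]{Proposition}
\newtheorem{coro}[thma]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Doubly Periodic Aztec Diamonds and the Directed Landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Domino shuffling grows a random tiling of the Aztec diamond one size at a time. We prove that for every doubly periodic weighting, the boundary of a polar frozen region converges, as a process in space and time, to the KPZ fixed point. This holds for general initial data and for all slopes outside a discrete set, which is empty for the two-periodic Aztec diamond. Diamonds grown from different points converge jointly to the directed landscape. The proof uses neither the inverse Kasteleyn matrix nor steepest descent. It rests on an identity valid for arbitrary positive weights: all minors of a matrix that counts paths hitting the frozen boundary are martingales under shuffling.
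\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

A uniformly random domino tiling of a large Aztec diamond is frozen near its four corners \cite{JPS}, and the boundaries of these \emph{polar regions} fluctuate like the Airy process \cite{Joh}. This is one time slice of a larger picture. The shuffling algorithm \cite{EKLP,Pro} couples the diamonds of all sizes, and under this coupling the boundary of a polar region is a corner growth model. Its full scaling limit is described by the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV,DV}.

With doubly periodic weights, a gas phase can join the solid and liquid ones \cite{KOS}, and the model is in general no longer a Schur process. Chhita and Johansson \cite{CJ} analyzed the two-periodic weighting along a diagonal and found the extended Airy kernel at both phase boundaries. Much is now known about a single large diamond. There are correlation kernels and local limits for general periods \cite{DK,BB,BdT}, the global height fluctuations have been identified \cite{BN}, and Airy limits of paths have been proved in the two-periodic model \cite{JM,CDF}. For the dynamics, the growth speed in the bulk was studied in \cite{CT}.

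This paper finds the space-time scaling limit of the polar boundaries for all doubly periodic weights. To our knowledge, no multi-time limit was previously known for a weighting with a gas phase. The growth model that arises has jump probabilities which depend jointly on position, height and time, and which are generally not periodic in time.

\subsection{Definition of the model}

We use the standard encoding of tilings by vertex-disjoint paths; see \cite{CD}, whose coordinates differ from ours by a shear. A path enters column $n\in\Z$ at some height, descends inside the column, and then passes to column $n+1$. At height $x$, a downward step has weight $c(x)$, a horizontal step to the next column has weight $d(x)$, and a step to height $x+1$ in the next column has weight $b(x)$. These steps are three of the four types of dominoes. The fourth type has weight $1$ after a gauge transformation at the black vertices, which preserves periodicity.

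Define matrices indexed by $\Z$ through their nonzero entries
\[
B(x,x)=d(x),\qquad B(x,x+1)=b(x),\qquad \Gamma(x,x-1)=c(x),
\]
and put $G=(I-\Gamma)^{-1}=\sum_{j\geq0}\Gamma^j$. The transfer matrix of the column is $V=GB$. With $\Delta(x)=d(x)+c(x)b(x-1)$, set
\[
\tilde b(x)=b(x),\qquad \tilde d(x)=d(x+1)\frac{\Delta(x)}{\Delta(x+1)},\qquad \tilde c(x+1)=c(x+1)\frac{\Delta(x)}{\Delta(x+1)}.
\]
Comparing entries gives $B(I-\tilde\Gamma)=(I-\Gamma)\tilde B$, that is,
\begin{equation}\label{swap}
V=GB=\tilde B\tilde G.
\end{equation}
We write the time and the column as subscripts. Shuffling updates the weights by
\begin{equation}\label{weights}
G_{t+1,n}=\tilde G_{t,n},\qquad B_{t+1,n}=\tilde B_{t,n+1};
\end{equation}
see \cite{CD}. The update is invertible, since $\Delta(x)=\tilde d(x)+b(x)\tilde c(x+1)$. Positive weights at one time therefore determine positive weights at all times $t\in\Z$.

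Shuffling updates the paths as follows; compare \cite{Nor,BF}. Keep the heights at which the paths enter the columns, and forget their heights between $G$ and $B$. Then sample their heights between $\tilde B$ and $\tilde G$ according to the weights. These are the new entry heights. By \eqref{swap} and the Lindstr\"om--Gessel--Viennot lemma, this takes weighted families of disjoint paths to weighted families of disjoint paths. A path at height $x$ with both options available moves up with probability
\[
p(x)=\frac{b(x)\tilde c(x+1)}{\tilde d(x)+b(x)\tilde c(x+1)}=\frac{b(x)c(x+1)}{\Delta(x+1)}.
\]
A path can only be blocked by the one above it. Hence the entry heights $X_t(n)$ of the top path evolve autonomously:
\begin{equation}\label{rule}
X_{t+1}(n)=\max\{X_t(n)+\xi_{t,n},\,X_t(n+1)\},\qquad \xi_{t,n}=\mathbf 1\{U_{t,n}<p_{t,n}(X_t(n))\},
\end{equation}
where the $U_{t,n}$ are independent and uniform on $[0,1]$.

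We run \eqref{rule} from arbitrary initial data $\Z\to\Z\cup\{-\infty\}$, with $-\infty+\xi=-\infty$, and we couple different data by using the same $U_{t,n}$. The map $x\mapsto x+\mathbf 1\{U<p(x)\}$ is nondecreasing, so the evolution preserves order and commutes with pointwise maxima.

The \emph{narrow wedge} is the initial condition with $X_0(0)=0$ and $X_0(n)=-\infty$ for $n\ne0$. In this case $X_t$ is the top path of a family of disjoint paths that enter column $-t$ and leave column $0$ at heights $0,-1,-2,\dots$, chosen according to the weights at time $t$. This family is the random tiling of the Aztec diamond of size $t$ \cite{EKLP,Pro}, and the polar region lies above $X_t$. The other three polar regions are treated by symmetry.

\subsection{Earlier approaches}

The KPZ fixed point was constructed in \cite{MQR} by solving TASEP for general initial data and taking the limit of a Fredholm determinant. Exact formulas also exist for growth models with several one-parameter families of inhomogeneities, attached to particles, sites or times \cite{KPS,BLSZ,MR,Ass}. In \eqref{rule}, the parameters are generated by a free two-dimensional array. Results on a single periodic diamond usually come from a saddle point analysis on the spectral curve, but the kernels involved do not give the joint law at several times along a characteristic.

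Our starting point is an observation from \cite{NQR,PNG}. In TASEP and in polynuclear growth, one move changes a hitting kernel by a rank one operator, and this lets one verify the backward equation for the known determinants. We show that this mechanism persists for every weighting of the square lattice, and that it yields a scaling limit even when no formula for the transition probabilities is at hand.

\subsection{Informal description of the results}

Add one more path to the picture, with plane waves as its boundary conditions at the far left and the far right. Its total weight on the event that it hits $X_t$ is a matrix indexed by the two waves. We prove that every minor of this matrix is a martingale.

For periodic weights, the matrix converges by Donsker's theorem to a Brownian hitting matrix. The transition probabilities of the KPZ fixed point are series in the minors of the latter, so the martingales identify the limit. Only positive plane waves are needed. For this reason the result requires no genericity assumption on the spectral curve.

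The method uses the autonomy of the top path. It does not treat the dynamics of the liquid-gas boundary.

\subsection{Organization}

Section~\ref{sec:results} states the results. Section~\ref{sec:asym} derives the limit theorems from the martingales and the plane wave estimates. Those two ingredients are proved in Section~\ref{sec:post}, together with the statements about the scaling constants.

\section{Background and results}\label{sec:results}

\subsection{Notation}

Let $\U$ be the space of upper semicontinuous functions $\R\to[-\infty,\infty]$ with hypograph convergence. Thus $f_r\to f$ if, for each $u$, we have $\limsup f_r(u_r)\le f(u)$ whenever $u_r\to u$, and $f_r(u_r)\to f(u)$ for some such sequence. This space is compact and metrizable, and the maximum of two functions is a continuous operation on it. We write
\[
\U_A=\{f\in\U: f(u)\le A(1+|u|)\text{ for all }u\},\qquad m_\mu(f)=\sup_u\,(f(u)+\mu|u|).
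\]
Brownian motions have diffusion coefficient $2$.

\subsection{The KPZ fixed point and the directed landscape}

Let $\cL$ be the directed landscape \cite{DOV}. The KPZ fixed point started from $f\in\U_A$ is the Markov process
\[
\fh_Tf(u)=\sup_{u'}\,\big(f(u')+\cL(u',0;u,T)\big);
\]
see \cite{MQR,NQR2}. Given $u_1<\dots<u_m$ and $y_1,\dots,y_m\in\R$, put
\[
\Phi_T(f)=\PP\big(\fh_Tf(u_i)\le y_i\text{ for }1\le i\le m\big).
\]
By the continuity and parabolic decay of $\cL$ \cite{DOV}, the map $T\mapsto\fh_Tf$ is continuous in $\U$ on $[0,\infty)$, with $\fh_0f=f$, and $f\mapsto\fh_Tf(u)$ is continuous on $\U_A$ for $T>0$. The one-point laws have no atoms in $\R$, so $\Phi_T$ is continuous on $\U_A$. This includes $f\equiv-\infty$, where $\Phi_T=1$. We use two further results.

\begin{thma}[\cite{MQR}, in the form given in {\cite[Section 1.1]{QR}}]\label{thm:MQR}
Let $\mathcal C$ be the upward contour formed by the two rays at angles $\pm\pi/3$ from a point of $(0,\infty)$, and let
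\[
\mathsf S_{T,u}(y)=\frac1{2\pi\mathrm i}\int_{\mathcal C}e^{Tz^3/3+uz^2+yz}\,dz.
\]
For a Brownian motion $\mathbf B$ started at $y$, let $\sigma_\pm=\inf\{u\ge0:\mathbf B(u)\le f(\pm u)\}$, and set
\[
\mathsf S^\pm_{T,u}(y,\eta)=\E_y\big[\mathsf S_{T,u-\sigma_\pm}(\mathbf B(\sigma_\pm)-\eta);\ \sigma_\pm<\infty\big].
\]
Then $\Phi_T(f)$ is the Fredholm determinant $\det(I-\mathcal K)$ on $\bigoplus_iL^2(y_i,\infty)$, where
\begin{align*}
\mathcal K_{ij}(\eta,\eta')={}&-\mathbf 1_{i<j}\,e^{(u_j-u_i)\partial^2}(\eta,\eta')+\int_\R\Big(\mathsf S^-_{T,-u_i}(y,\eta)\,\mathsf S_{T,u_j}(y-\eta')\\
&+\mathsf S_{T,-u_i}(y-\eta)\,\mathsf S^+_{T,u_j}(y,\eta')-\mathsf S^-_{T,-u_i}(y,\eta)\,\mathsf S^+_{T,u_j}(y,\eta')\Big)\,dy.
\end{align*}
\end{thma}

\begin{thma}[{\cite[Theorem 1.1 and Remark 1.2]{DZ}}]\label{thm:DZ}
Let $\mathcal M(u,s;u',s')$, $s<s'$, be a real random field whose coordinates range over a countable dense subset of $\R$. Suppose that $\mathcal M(o;p)+\mathcal M(p;q)\le\mathcal M(o;q)$, that the increments of $\mathcal M$ over consecutive time intervals are independent, and that $\mathcal M(p;\cdot)$ has the law of $\cL(p;\cdot)$ for each $p$. Then $\mathcal M$ extends continuously to a directed landscape.
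\end{thma}

\subsection{Martingales for arbitrary weights}

A \emph{right wave} is a family of positive column vectors $\psi_{t,n}$, and a \emph{left wave} is a family of positive row vectors $\phi_{t,n}$, such that
\begin{equation}\label{waves}
\begin{aligned}
\psi_{t,n}&=\tilde B_{t,n}\psi_{t+1,n},&\psi_{t+1,n}&=\tilde G_{t,n}\psi_{t,n+1},\\
\phi_{t+1,n}&=\phi_{t,n}\tilde B_{t,n},&\phi_{t,n+1}&=\phi_{t+1,n}\tilde G_{t,n}.
\end{aligned}
\end{equation}
In particular $\psi_{t,n}=V_{t,n}\psi_{t,n+1}$ and $\phi_{t,n+1}=\phi_{t,n}V_{t,n}$.

We say that a path \emph{hits} $X_t$ if it leaves some column $n$ from a height at most $X_t(n)$. Let $P_m$ be the projection onto heights greater than $m$, with $P_{-\infty}=I$. If $X_t$ is finite at only finitely many sites, the weight of the paths that hit it is
\begin{equation}\label{H}
H_t(\phi,\psi)=\phi_{t,-N}\Big[\prod_{n=-N}^{N-1}V_{t,n}-\prod_{n=-N}^{N-1}G_{t,n}P_{X_t(n)}B_{t,n}\Big]\psi_{t,N}.
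\end{equation}
The matrix in brackets is nonnegative, and the expression does not depend on $N$ once $N$ is large.

\begin{thma}\label{thm:mart}
Take arbitrary positive weights, and let $X_0$ be finite at finitely many sites. Let $\phi_1,\dots,\phi_m$ be left waves and $\psi_1,\dots,\psi_m$ right waves with all $H_0(\phi_i,\psi_j)$ finite. Then $\det[H_t(\phi_i,\psi_j)]_{i,j=1}^m$, $t\geq0$, is a martingale.
\end{thma}

\subsection{Periodic weights}

From now on the weights have period $k$ in $x$ and period $\ell$ in $n$. On vectors $q^xe(x)$ with $e$ of period $k$, the matrices above act as $k\times k$ matrices depending on $q$. Let
\[
W_t(q)=V_{t,0}\cdots V_{t,\ell-1},\qquad \zeta_*=\max_n\frac1k\sum_{x=1}^k\log c_{0,n}(x).
\]
For $\zeta>\zeta_*$ the matrix $W_0(e^\zeta)$ has finite positive entries. We write its Perron root as $e^{\ell\alpha(\zeta)}$.

\begin{prop}\label{prop:waves}
We have $\alpha''>0$. There exist a real analytic function $\beta$ on $(\zeta_*,\infty)$ and waves $\phi_\zeta,\psi_\zeta$ such that, with $F(\zeta)=\zeta x-\alpha(\zeta)n-\beta(\zeta)t$,
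\[
\partial_\zeta\log\psi_\zeta(t,n,x)=F'(\zeta)+O(1),\qquad \partial_\zeta\log\phi_\zeta(t,n,x)=-F'(\zeta)+O(1).
\]
The pointwise product $\phi_\zeta\psi_\zeta$ is $k$-periodic in $x$, has average $1$ over a period, and is bounded away from zero. The Doob transform of the time $t$ weights by $\psi_\zeta$ is a random walk whose step probabilities are periodic and bounded away from zero. Its asymptotic mean and variance per column are $\alpha'(\zeta)$ and $\alpha''(\zeta)$. All bounds are uniform in $(t,n,x)\in\Z^3$ and locally uniform in $\zeta$.
\end{prop}

The parameter $\zeta$ labels the slope $\alpha'(\zeta)\in(-\infty,1)$ of the top path. Define
\[
v=\beta''/\alpha'',\qquad \kappa=\beta'''-v\alpha'''=\alpha''v'.
\]

\begin{prop}\label{prop:kappa}
For every periodic weighting, $\kappa>0$ outside a discrete subset of $(\zeta_*,\infty)$.
\end{prop}

\subsection{At the frozen boundary}

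Fix $\zeta_0$ with $\kappa(\zeta_0)>0$. In the following formulas $v$, $\kappa$ and the derivatives of $\alpha,\beta$ are evaluated at $\zeta_0$. For large $r$, give the lattice point $(t,n,x)$ the coordinates
\begin{equation}\label{scaling}
s=\frac{\kappa t}{2r^3},\qquad u=\frac{\alpha''(n+vt)}{2r^2},\qquad y=\frac{x-\alpha'n-\beta't}{r}.
\end{equation}
Here $(t,n,x)$ is measured from an origin in $\Z^3$ which may depend on $r$ in any way. Let $h^r_s\in\U$ be the function $X_t$ in these coordinates, with $t=\lfloor2r^3s/\kappa\rfloor$, extended by $-\infty$ between lattice sites.

\begin{thma}\label{thm:main}
Suppose that $h_0^r\in\U_A$ for a fixed $A$, and that $h^r_0\to f\not\equiv-\infty$. Then for all $0<s_1<\dots<s_m$,
\[
(h^r_{s_1},\dots,h^r_{s_m})\longrightarrow(\fh_{s_1}f,\dots,\fh_{s_m}f)
\]
in distribution in $\U^m$ as $r\to\infty$. For the narrow wedge, that is, for the growing Aztec diamond, the linear interpolations also converge in the topology of locally uniform convergence.
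\end{thma}

For $s<s'$, start a narrow wedge at the time and column corresponding to $(s,u)$, at a height in $k\Z$. Let $\cL^r(u,s;u',s')$ be the rescaled height of its solution at the time and column corresponding to $(s',u')$, minus the rescaled starting height. By periodicity, the choice of the multiple of $k$ does not matter.

\begin{thma}\label{thm:DL}
The finite-dimensional distributions of $\cL^r$ converge to those of the directed landscape.
\end{thma}

Since the origin is free, we may put it at time $-N$ and take $2r^3=\kappa N$. This gives a statement about one diamond with prescribed weights.

\begin{coro}
In the Aztec diamond of size $N$ with any doubly periodic weights, the boundary of a polar region, rescaled by \eqref{scaling} at a slope where $\kappa>0$, converges locally uniformly in distribution to $\mathcal A_2(u)-u^2$, where $\mathcal A_2$ is the Airy process.
\end{coro}

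\subsection{The two-periodic Aztec diamond}

The model of \cite{CJ} has, up to gauge equivalence, $k=2$, $\ell=1$, $c=1$ and $b(x)=d(x)=a^{(-1)^x}$.

\begin{prop}\label{prop:two}
For these weights and any $a>0$, we have $\zeta_*=0$ and
\[
\alpha(\zeta)=\zeta+\operatorname{arsinh}\frac{a+a^{-1}}{2\sinh\zeta},\qquad \beta(\zeta)=\frac12\big(\alpha(\zeta)+\log\sinh\zeta\big)+\mathrm{const}.
\]
Moreover $\kappa(\zeta)>0$ for all $\zeta>0$, so Theorems~\ref{thm:main} and~\ref{thm:DL} hold at every slope.
\end{prop}

\subsection{Open problems}

The main question left open is whether the liquid-gas boundary also converges to the KPZ fixed point under shuffling. There is no evident autonomous path at that boundary, and we do not know a substitute for Theorem~\ref{thm:mart}. The same difficulty arises at the frozen regions which, for larger periods, lie along the sides of the diamond. We also expect, but do not prove, that the exceptional set in Proposition~\ref{prop:kappa} is always empty.

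\section{Asymptotic computations}\label{sec:asym}

Here we prove Theorems~\ref{thm:main} and~\ref{thm:DL}, taking Theorem~\ref{thm:mart} and Proposition~\ref{prop:waves} as given. Rescaled times lie in a bounded interval $[0,S]$. All estimates are uniform in the choice of origin.

\subsection{Basic formulas}

Multiply $\psi_\zeta$ by a constant and $\phi_\zeta$ by its inverse so that $\psi_\zeta=1$ at the origin. For real $z,w$ put $\phi^z=\phi_{\zeta_0-z/r}$ and $\psi^w=\psi_{\zeta_0+w/r}$. By \eqref{scaling},
\[
\alpha''n+\beta''t=2r^2u,\qquad \alpha'''n+\beta'''t=2r^3s+O(r^2|u|).
\]
Proposition~\ref{prop:waves} and Taylor's formula therefore give, for fixed $z$ and $w$,
\begin{equation}\label{expand}
\frac{\phi^z}{\phi^0}=e^{zy+z^2u-z^3s/3+O((1+|u|)/r)},\qquad \frac{\psi^w}{\psi^0}=e^{wy-w^2u-w^3s/3+O((1+|u|)/r)},
\end{equation}
uniformly in $y$ and $u$.

Let $z,w>0$. Suppose that $X_t$ is finite at finitely many sites, and let $h$ be its rescaling. Write $H^r(z,w)=r^{-1}H_t(\phi^z,\psi^w)$. Splitting the paths in \eqref{H} at the column $n_*$ closest to $u=0$ gives
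\begin{equation}\label{split}
H^r(z,w)=\frac1r\sum_{x\in\Z}(\phi^z\psi^w)(t,n_*,x)\,\PP_x(Z\text{ hits }X_t).
\end{equation}
Here $Z$ enters column $n_*$ at height $x$. To the right it is the Doob transform by $\psi^w$. To the left it is, independently, the backward Doob transform by $\phi^z$.

\begin{lemma}\label{lem:bounds}
Fix $z,w,\mu>0$. For all sufficiently large $r$, uniformly in $h$, $x$ and $u$,
\begin{gather}
\PP_x(Z\text{ hits }X_t)\le4e^{-\mu(y-m_\mu(h))},\label{hit}\\
C^{-1}e^{(z+w)h(u)+(z^2-w^2)u-|u|}\le(z+w)\,e^{s(z^3+w^3)/3}H^r(z,w)\le Ce^{(z+w)m_{2(z+w)}(h)}.\label{twosided}
\end{gather}
The constant $C$ depends only on the weights and on $\zeta_0$.
\end{lemma}

\begin{proof}
Evaluated at the entry heights of the right half of $Z$, the ratio $\psi^{w-\mu}/\psi^w$ is a positive martingale. By \eqref{expand}, up to a factor that depends only on time, it equals
\[
\exp\big(-\mu y-(\mu^2-2\mu w)|u|+O((1+|u|)/r)\big).
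\]
If $Z$ hits $X_t$ in column $n$, it enters column $n+1$ at height at most $X_t(n)+1$. For large $r$ this expression is then at least $e^{-\mu m_\mu(h)-o(1)}$. The maximal inequality bounds the probability of this event by $2e^{-\mu(y-m_\mu(h))}$. The left half is treated in the same way with $\phi^{z-\mu}/\phi^z$. This proves \eqref{hit}.

For the upper bound in \eqref{twosided}, insert \eqref{expand} into \eqref{split}. Bound the probability by $1$ when $y\le m_\mu(h)$ and by \eqref{hit} otherwise, with $\mu=2(z+w)$. For the lower bound, every path entering column $n$ at height at most $X_t(n)$ hits $X_t$. Hence $rH^r\ge\sum_{x\le X_t(n)}(\phi^z\psi^w)(t,n,x)$, and we apply \eqref{expand} again.
\end{proof}

\subsection{Upper bounds on the top path}

The $1\times1$ minors give a bound that holds at all times at once. It plays the role of the exponential moment identity of \cite{EJS}. For $M,L,R,K\ge1$, put
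\begin{equation}\label{tent}
e_K(u)=M+R+8KL+3K^2S-K|u|.
\end{equation}

\begin{lemma}\label{lem:tent}
Suppose that $h^r_0\le M$ on $[-L,L]$ and $h_0^r=-\infty$ elsewhere. For $r\ge r_0(K,S)$,
\[
\PP\big(h^r_s(u)>e_K(u)\text{ for some }s\le S,\ u\in\R\big)\le Ce^{-4KR}.
\]
\end{lemma}

\begin{proof}
Take $(z,w)=(3K,K)$. By \eqref{twosided}, the nonnegative martingale $4KH^r(z,w)$ starts below $Ce^{4K(M+8KL)}$. If $h^r_s(u)>e_K(u)$ at some $u\ge0$, then at that time it is at least
\[
C^{-1}\exp\big(4K(M+R+8KL)+(12-\tfrac{28}3)K^3S+(4K^2-1)u\big).
\]
The maximal inequality gives the claim for $u\geq0$. For $u\le0$, exchange $z$ and $w$.
\end{proof}

\begin{lemma}\label{lem:far}
Let $h_0^r\in\U_A$ and $K=A+2$. Let $h^{r,L}$ be the solution whose initial data equal $h^r_0$ for $|u|>L$ and $-\infty$ elsewhere. There is $C_1=C_1(A,S)$ such that for $r\ge r_0(K,S)$, with probability at least $1-Ce^{-4R}$,
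\[
h^r_s(u)\le C_1+R+K|u|,\qquad h^{r,L}_s(u)\le C_1+R+K|u|-L
\]
for all $s\le S$, $u\in\R$ and $L\ge1$.
\end{lemma}

\begin{proof}
Restrict the initial data to $[j-\frac12,j+\frac12]$ for $j\in\Z$. Apply Lemma~\ref{lem:tent} with the origin moved to a lattice point next to $(s,u,y)=(0,j,0)$, and with $R+|j|$ in place of $R$. Outside an event of probability $Ce^{-4(R+|j|)}$, the resulting solution is at most
\[
C(A,S)+A|j|+R+|j|-K|u-j|\le C(A,S)+R+K|u|-|j|.
\]
Now sum the probabilities over $j$, and recall that the evolution commutes with maxima.
\end{proof}

\subsection{The Brownian hitting matrix}

Fix $M,L,R,S$, and let $\mathcal E$ be the compact set of $h\in\U$ with $h\le e_K+1$ for every integer $K\ge1$. For $h\in\mathcal E$, let $\sigma_\pm$ be the hitting times of Theorem~\ref{thm:MQR}, with $h$ in place of $f$. Define
\begin{align}
g^\pm_z(y)&=\E_y\big[e^{z\mathbf B(\sigma_\pm)-z^2\sigma_\pm};\ \sigma_\pm<\infty\big],\notag\\
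\cH_h(z,w)&=\int_\R\big(g_z^-(y)e^{wy}+e^{zy}g_w^+(y)-g_z^-(y)g_w^+(y)\big)\,dy.\label{cH}
\end{align}
This is the Brownian scattering transform of \cite{MQR,QR}, tested against exponentials.

\begin{lemma}\label{lem:analytic}
For $h\in\mathcal E$, the function $\cH_h$ is analytic for $|\arg z|,|\arg w|<2\pi/5$. With $\varrho=1+|z|+|w|$, it satisfies
\begin{equation}\label{growth}
|\cH_h(z,w)|\le(|z|+|w|)^{-1}\exp(C_0S\varrho^3+C'\varrho^2),
\end{equation}
where $C_0$ is absolute and $C'$ depends only on $M,L,R$. The bound remains valid with absolute values taken inside all integrals and expectations.
\end{lemma}

\begin{proof}
For real $\nu$ we have $\E_y[e^{\nu\mathbf B(\sigma_\pm)-\nu^2\sigma_\pm};\sigma_\pm<\infty]\le e^{\nu y}$. Also $\mathbf B(\sigma_\pm)\le h(\pm\sigma_\pm)$. So if $\nu<\Re z$ and $K$ is an integer with $K\ge(\nu^2+|z|^2)/(\Re z-\nu)$, then
\[
|g_z^\pm(y)|\le e^{\nu y+(\Re z-\nu)m_K(h)},\qquad m_K(h)\le M+R+1+8KL+3K^2S.
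\]
Choose $\nu=\frac12\Re z$ for $y\le0$, and $\nu=-2(|z|+|w|)$ for $y>0$. In both cases $\Re z-\nu$ and $K$ can be bounded by an absolute multiple of $\varrho$. Treat $g_w^\pm$ in the same way. The integrand in \eqref{cH} is then at most $\exp(C_0S\varrho^3+C'\varrho^2-\frac12\Re(z+w)|y|)$, which gives \eqref{growth} after increasing $C'$. These dominations are locally uniform in $z$ and $w$, which gives analyticity.
\end{proof}

\begin{lemma}\label{lem:conv}
Let $z,w>0$. Consider rescaled configurations $h^r\to h\in\mathcal E$, each finite at finitely many sites, at times $s_r\to s$. If $\limsup_rm_K(h^r)<\infty$ for every $K$, then
\[
H^r(z,w)\to e^{-s(z^3+w^3)/3}\cH_h(z,w).
\]
\end{lemma}

\begin{proof}
The two halves of $Z$ are random walks modulated by the finite chain $(n\bmod\ell,\ x\bmod k)$. Their step probabilities are uniformly positive and their increments have uniformly exponential tails, so Donsker's theorem applies uniformly. By Proposition~\ref{prop:waves} and \eqref{scaling}, if the rescaled starting height tends to $y$, then $Z$ converges to $y+\mathbf Z$. Here $\mathbf Z$ is a two-sided Brownian motion from $0$, with outward drift $2z$ on the left and $2w$ on the right.

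Apply \eqref{hit} to the restriction of $h^r$ to $|u|\geq A$. Since $m_{\mu+1}(h^r)$ is bounded, the probability of a hit there tends to $0$ as $A\to\infty$, uniformly in large $r$. Under hypograph convergence, suprema over open intervals are lower semicontinuous and suprema over compact intervals are upper semicontinuous. The hitting probability in \eqref{split} therefore converges to $\PP(\sup(h-\mathbf Z)\ge y)$, unless $y$ is one of the countably many atoms of $\sup(h-\mathbf Z)$.

Now group the sum in \eqref{split} into periods, over which $\phi^0\psi^0$ has average $1$. Dominated convergence, justified by \eqref{hit}, gives
\[
H^r(z,w)\to e^{-s(z^3+w^3)/3}\int_\R e^{(z+w)y}\,\PP\big(\sup(h-\mathbf Z)\ge y\big)\,dy.
\]
By Girsanov's theorem, the two halves of $y+\mathbf Z$ hit the hypograph of $h$ with probabilities $e^{-zy}g_z^-(y)$ and $e^{-wy}g_w^+(y)$. The halves are independent, so the integral equals \eqref{cH}.
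\end{proof}

\begin{lemma}\label{lem:minors}
There is an absolute constant $C_2$ with the following property. Let $s\le S$ and $f\in\mathcal E$. Let $(\tau,h)$ be a random element of $[0,s]\times\mathcal E$ such that
\begin{equation}\label{minors}
\E\det\big[e^{-\tau(z_i^3+w_j^3)/3}\cH_h(z_i,w_j)\big]_{i,j=1}^N=\det\big[\cH_f(z_i,w_j)\big]_{i,j=1}^N
\end{equation}
for all $N$ and all $z_i,w_j>0$. Then $\E\,\Phi_{T+s-\tau}(h)=\Phi_{T+s}(f)$ for every $T\ge C_2S$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:analytic} and the identity theorem, \eqref{minors} extends to $z_i,w_j\in\mathcal C$. Put the vertex of $\mathcal C$ at the integer $m$ appearing in the definition of $\Phi$. On $\mathcal C$ we have $\Re z^3=-|z|^3+O(|z|^2)$. Take $C_2=13C_0$. For $T'\ge C_2S$ and initial data $h\in\mathcal E$, the bound \eqref{growth} lets us use Fubini's theorem in Theorem~\ref{thm:MQR}. The kernel for $\Phi_{T'}(h)$ becomes
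\begin{align*}
\mathcal K_{ij}(\eta,\eta')={}&-\mathbf 1_{i<j}\,e^{(u_j-u_i)\partial^2}(\eta,\eta')\\
&+\frac1{(2\pi\mathrm i)^2}\int_{\mathcal C}\int_{\mathcal C}e^{-u_iz^2-\eta z}\,e^{u_jw^2-\eta'w}\,e^{T'(z^3+w^3)/3}\cH_h(z,w)\,dz\,dw.
\end{align*}
For $\eta,\eta'\ge\min_i y_i$, the double integral is $O(e^{-m\eta-m\eta'})$. The first term is Gaussian in $\eta-\eta'$ and is present only for $i<j$. Consequently
\[
|e^{i\eta-j\eta'}\mathcal K_{ij}(\eta,\eta')|\le Ce^{-\eta'},\qquad 1\le i,j\le m,
\]
uniformly over $h\in\mathcal E$ and $T'\in[T,T+s]$. By Hadamard's inequality, the $N$th term of the Fredholm series is at most $C^NN^{N/2}/N!$.

We may therefore put $T'=T+s-\tau$ and take expectations term by term. By multilinearity, each term is a finite sum of absolutely convergent integrals of minors of $e^{T'(z^3+w^3)/3}\cH_h(z,w)$, with coefficients that do not depend on $(T',h)$. By \eqref{minors}, the expectation of each such minor is the corresponding minor of $e^{(T+s)(z^3+w^3)/3}\cH_f(z,w)$. The resulting series is the one for $\Phi_{T+s}(f)$.
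\end{proof}

\subsection{Transition probabilities}

\begin{prop}\label{prop:step}
For all $A,T,s>0$ and $s_r\to s$,
\begin{equation}\label{step}
\sup_{h^r_0\in\U_A}\big|\E\,\Phi_T(h^r_{s_r})-\Phi_{T+s}(h^r_0)\big|\longrightarrow0.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: short times and compact support.} Suppose that $s<S=T/C_2$, and that $h_0^r\le M$ on $[-L,L]$ and $h^r_0=-\infty$ elsewhere. By compactness we may assume that $h^r_0\to f$.

Fix $R\ge1$. Let $K_r\to\infty$ so slowly that Lemma~\ref{lem:tent} applies to all integers $K\le K_r$. Let $\tau_r$ be the minimum of $s_r$ and the first time at which $h^r$ exceeds one of these $e_K$ somewhere. Then
\[
\PP(\tau_r<s_r)\le Ce^{-4R}.
\]
In one step of \eqref{rule}, each new value exceeds an old value at rescaled distance $O(r^{-2})$ by at most $O(r^{-1})$. So for each fixed $K$ and large $r$, we have $h^r_{\tau_r}\le e_K+1$ surely.

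Along a subsequence, $(\tau_r,h^r_{\tau_r})$ converges in law to some $(\tau,h)\in[0,s]\times\mathcal E$, and $\PP(\tau<s)\le Ce^{-4R}$. Apply optional stopping to the martingales of Theorem~\ref{thm:mart}. At time $\tau_r$ the entries $H^r(z_i,w_j)$ are uniformly bounded, by \eqref{twosided}. Lemma~\ref{lem:conv} and the Skorokhod representation then give \eqref{minors}. Hence $\E\,\Phi_{T+s-\tau}(h)=\Phi_{T+s}(f)$ by Lemma~\ref{lem:minors}.

The function $\Phi_T$ takes values in $[0,1]$ and is continuous on each $\U_{A'}$. It follows that
\[
\limsup_r\big|\E\,\Phi_T(h^r_{s_r})-\Phi_{T+s}(f)\big|\le 2Ce^{-4R},
\]
and we let $R\to\infty$.

\emph{Step 2: short times and general data.} Keep $s<T/C_2$, and let $h^r_0\in\U_A$. Write $h^r=\max(\bar h^{r,L},h^{r,L})$, where $\bar h^{r,L}$ starts from the restriction of $h_0^r$ to $[-L,L]$. On the event of Lemma~\ref{lem:far}, all three solutions stay in one set $\U_{A'}$, with $A'$ depending on $R$. On the same event $h^{r,L}\to-\infty$ in $\U$ as $L\to\infty$, uniformly in $r$, in time and in the data.

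The maximum is uniformly continuous on $\U^2$, and $\Phi_T$ and $\Phi_{T+s}$ are uniformly continuous on $\U_{A'}$. Replacing $h^r$ by $\bar h^{r,L}$ in \eqref{step} therefore costs at most $Ce^{-4R}$ plus a term that vanishes as $L\to\infty$. Apply Step 1, then let $L\to\infty$, and then $R\to\infty$.

\emph{Step 3: all times.} Divide $[0,s_r]$ into $N$ equal parts, with $s/N<T/C_2$. By Lemma~\ref{lem:far}, the states at the division points lie in a fixed $\U_{A'}$ with probability as close to $1$ as we wish. Step 2 holds for any origin. By the Markov property, it shows that consecutive terms of the sequence
\[
\E\,\Phi_{T+s-js/N}\big(h^r_{js_r/N}\big),\qquad j=0,\dots,N,
\]
differ by $o(1)$, uniformly in the data. Summing these differences proves \eqref{step}.
\end{proof}

\subsection{Conclusion of the proofs of Theorems~\ref{thm:main} and~\ref{thm:DL}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
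Let $s_r\to s>0$, and let $h$ be a subsequential limit in law of $h^r_{s_r}$. By Lemma~\ref{lem:far}, these functions lie in a fixed $\U_{A'}$ with probability close to $1$. Proposition~\ref{prop:step} then gives $\E\,\Phi_T(h)=\Phi_{T+s}(f)$ for every $T>0$ and every choice of the points $u_i,y_i$. So $\fh_Th$, driven by an independent landscape, has the law of $\fh_{T+s}f$. Letting $T\to0$ shows that $h$ has the law of $\fh_sf$.

This holds for every convergent sequence of data in $\U_A$ and every sequence of origins. Hence the transition kernels converge uniformly on $\U_A$ when tested against continuous functions on $\U$. The Markov property and Lemma~\ref{lem:far} now give the joint convergence at several times.

For the narrow wedge, we strengthen the topology by a resampling argument in the style of \cite{CH}. Couple so that $h^r_s\to h$ almost surely in $\U$. Since $h$ is continuous, $h^r_s\le h+o(1)$ uniformly on compact sets. It remains to exclude downward spikes.

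Fix $\epsilon,\delta>0$. For $u\in\delta\Z$ and $y\in\epsilon\Z$, let $E_r(u,y)$ be the event that the graph of $h^r_s$ meets both boxes
\[
[u-2\delta,u-\delta]\times[y-\epsilon,y+\epsilon],\qquad [u+\delta,u+2\delta]\times[y-\epsilon,y+\epsilon],
\]
and lies below $y-2\epsilon$ at some lattice site of $[u-\delta,u+\delta]$. Condition on the top path up to its first visit to the left box and from its last visit to the right box, and on all lower paths of the Aztec diamond. The remaining piece is a bridge of the walk in Proposition~\ref{prop:waves}, conditioned to avoid the second path.

The weight of a bridge is proportional to the product of the face weights below it, and the conditioning event is increasing. By the FKG inequality, the piece stochastically dominates the unconditioned bridge. The invariance principle for bridges, which follows from Donsker's theorem and the local limit theorem for these finitely modulated walks, gives
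\[
\limsup_r\PP(E_r(u,y))\le e^{-\epsilon^2/(4\delta)}.
\]

Suppose that $h$ oscillates by less than $\epsilon/4$ on $[u-2\delta,u+2\delta]$, and that $|h(u)-y|\le\epsilon/2$. Then hypograph convergence forces visits to both boxes for all large $r$. A lattice site of $[u-\delta,u+\delta]$ with $h_s^r<h-3\epsilon$ thus implies $E_r(u,y)$. A bounded window contains $O(1/(\epsilon\delta))$ pairs $(u,y)$. Letting $r\to\infty$, then $\delta\to0$, and then enlarging the range of heights, we see that on any compact interval such a site exists with probability tending to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DL}]
Restrict the coordinates to a countable dense set containing the points of interest. By the narrow wedge case of Theorem~\ref{thm:main}, $\cL^r(p;\cdot)$ converges in finite-dimensional distributions to $\cL(p;\cdot)$ for each $p$. In particular $\cL^r$ has subsequential limits in the product topology.

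Increments over consecutive time intervals use disjoint sets of variables $U_{t,n}$, so they are independent. The solution started from $o$ dominates the narrow wedge at $p$ whose height is that of the solution, rounded down to $k\Z$. By monotonicity,
\[
\cL^r(o;p)+\cL^r(p;q)\le\cL^r(o;q)+k/r.
\]
Every subsequential limit therefore satisfies the hypotheses of Theorem~\ref{thm:DZ}.
\end{proof}

\section{Postponed proofs}\label{sec:post}

\subsection{Proof of Theorem~\ref{thm:mart}}

Consider one column and a height $m\in\Z$. If $\xi$ is a Bernoulli variable with mean $p(m)$, then
\begin{equation}\label{local}
\E[P_mVP_{m+\xi}]=GP_mB.
\end{equation}
To see this, compare the entries at $(x,x')$. Both sides vanish if $x\le m$ or $x'\le m$. Both equal $V(x,x')$ if $x>m$ and $x'\ge m+2$. Finally, for $x>m$,
\[
V(x,m+1)=G(x,m+1)d(m+1)+G(x,m)b(m)=G(x,m+1)\Delta(m+1).
\]
Since $1-p(m)=d(m+1)/\Delta(m+1)$, both sides of \eqref{local} equal $G(x,m+1)d(m+1)$ at $(x,m+1)$. For $m=-\infty$ the identity is trivial.

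By \eqref{rule}, $P_{X_t(n)+\xi_{t,n}}P_{X_t(n+1)}=P_{X_{t+1}(n)}$. Together with \eqref{swap} and \eqref{weights}, this gives, for large $N$,
\[
\prod_{n=-N}^{N-1}P_{X_t(n)}V_{t,n}P_{X_t(n)+\xi_{t,n}}=\tilde B_{t,-N}\Big[\prod_{n=-N}^{N-2}G_{t+1,n}P_{X_{t+1}(n)}B_{t+1,n}\Big]\tilde G_{t,N-1}.
\]
The same identity holds with all projections removed. By \eqref{waves}, the two outer factors carry the waves from time $t$ to time $t+1$. Therefore
\begin{equation}\label{next}
H_{t+1}(\phi,\psi)=\phi_{t,-N}\Big[\prod_nV_{t,n}-\prod_nP_{X_t(n)}V_{t,n}P_{X_t(n)+\xi_{t,n}}\Big]\psi_{t,N}.
\end{equation}

Given the past, only finitely many of the independent coins $\xi_{t,n}$ matter, and each of their outcomes has positive probability. By \eqref{local} and Tonelli's theorem, the conditional mean of \eqref{next} is $H_t(\phi,\psi)$. In particular, all the entries remain finite.

Now $P_{m+\xi}=P_m-\xi(P_m-P_{m+1})$, and $P_m-P_{m+1}$ has rank one. So if all other coins are fixed at any values in $[0,1]$, the matrix $[H_{t+1}(\phi_i,\psi_j)]$ is an affine function of $\xi_{t,n}$ whose slope has rank at most one. Its determinant is then affine in $\xi_{t,n}$ as well. In the conditional expectation of the determinant we may thus replace the coins, one at a time, by their means. By \eqref{local}, the result is $\det[H_t(\phi_i,\psi_j)]$. \qed

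\subsection{Proof of Proposition~\ref{prop:waves}}

The proposition reflects two known features of periodic shuffling: the weights remain in a compact set, and they move linearly on a Jacobian \cite{GK,CT,BB}. We give a direct proof of what is needed, which also covers singular spectral curves.

\emph{Step 1: construction.} The matrices $W_t$ and $W_{t+1}$ are cyclic permutations of one product, and $W_t\tilde B_{t,0}=\tilde B_{t,0}W_{t+1}$. So all the $W_t$ have the same characteristic polynomial.

For $q=e^\zeta$ with $\zeta>\zeta_*$, let $e_t$ be the right Perron vector of $W_t(q)$ with $e_t(0)=1$. Then $\tilde B_{t,0}e_{t+1}=\lambda_te_t$ for some $\lambda_t>0$. Define $\Lambda_t$ for $t\in\Z$ by $\Lambda_0=1$ and $\Lambda_{t+1}=\lambda_t\Lambda_t$. Set
\[
\psi_{t,0}(x)=q^xe_t(x)/\Lambda_t,\qquad \psi_{t,n+\ell}=e^{-\ell\alpha}\psi_{t,n},\qquad \psi_{t,n}=V_{t,n}\psi_{t,n+1}.
\]
The first relation in \eqref{waves} holds for $n\in\ell\Z$ by construction. If it holds at $n+1$, then \eqref{swap} and \eqref{weights} give both relations for $\psi$ at $n$. So $\psi$ is a right wave. Define $\phi$ from the left Perron vectors, normalized so that $\phi\psi$ has average $1$. This pairing is preserved by the relations \eqref{waves}, so $\phi$ is a left wave.

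\emph{Step 2: uniform ellipticity.} Fix $\zeta_1>\zeta_*$ and $\psi=\psi_{\zeta_1}$. Since $(I-\Gamma_{t,n})\psi_{t,n}=B_{t,n}\psi_{t,n+1}$, the three numbers
\[
c(x)\frac{\psi_{t,n}(x-1)}{\psi_{t,n}(x)},\qquad d(x)\frac{\psi_{t,n+1}(x)}{\psi_{t,n}(x)},\qquad b(x)\frac{\psi_{t,n+1}(x+1)}{\psi_{t,n}(x)}
\]
add up to $1$. They are the step probabilities of the Doob transform. Their products over the $k\ell$ sites of a fundamental domain are, respectively,
\[
q^{-k\ell}\prod c,\qquad e^{-k\ell\alpha}\prod d,\qquad q^{k\ell}e^{-k\ell\alpha}\prod b.
\]
The update preserves $\prod b$, $\prod c$ and $\prod d$. As every probability is at most $1$, they are all at least some $\epsilon>0$ independent of $t$. Normalizing the last two of them at time $t+1$ shows that the Doob transform of $\tilde B_{t,n}=B_{t+1,n-1}$ is a stochastic matrix whose nonzero entries are also at least $\epsilon$.

After conjugation by $\psi_{\zeta_1}$, the matrices $W_t(e^\zeta)$ thus form a precompact family of analytic perturbations of positive stochastic matrices. Hence there is a complex disc $\mathbb D$ around $\zeta_1$, of radius less than $1$ and independent of $t$, on which the Perron data are analytic. Shrinking $\mathbb D$, we may assume that $e_t(x)$, $\lambda_t$ and $\phi\psi$, each divided by its value at $\zeta_1$, stay within $\frac12$ of $1$. The same disc works for all nearby weights. With $A_t=\partial_\zeta\log\Lambda_t$, we obtain on a smaller disc
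\begin{equation}\label{almost}
\partial_\zeta\log\psi_\zeta=x-\alpha'n-A_t+O(1),\qquad \partial_\zeta\log(\phi_\zeta\psi_\zeta)=O(1),\qquad A_{t+1}-A_t=O(1).
\end{equation}

At $\zeta_1$, the function $\phi\psi/k$ is the stationary law of the entry height modulo $k$, so it is bounded below. The limiting cumulant generating function of the walk, per column, is $\alpha(\zeta_1+\cdot)-\alpha(\zeta_1)$. Its variance $\alpha''(\zeta_1)$ is positive, because an extra descent of length $k$ has probability at least $\epsilon^k$ and leaves the height modulo $k$ unchanged.

\emph{Step 3: linear growth in time.} It remains to show that $A_t=t\beta'+O(1)$ for an analytic function $\beta'$. Let $N=t'-t>0$ be divisible by $\ell$. Repeated use of \eqref{swap} gives
\[
W_t^{N/\ell}=\mathsf B\mathsf R^{-1},\qquad \mathsf B=\tilde B_{t,0}\cdots\tilde B_{t'-1,0},\qquad \mathsf R^{-1}=\tilde G_{t'-1,0}\,\tilde G_{t'-2,1}\cdots\tilde G_{t,N-1}.
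\]
Here $\mathsf B$ is a polynomial of degree $N$ in $q$, and $\mathsf R$ is a polynomial in $1/q$. Writing $\rho$ for the eigenvalue and $\Lambda=\Lambda_{t'}/\Lambda_t$, we have
\begin{equation}\label{twoways}
\mathsf Be_{t'}=\Lambda e_t,\qquad \mathsf Re_{t'}=\Lambda\rho^{-N/\ell}e_t.
\end{equation}

Assume for the moment that the eigenvalues of $W_0(q)$ are distinct for generic $q$, and that no $\det B_{0,n}$ shares a zero with any $\det(I-\Gamma_{0,n'})$. Such weights are dense. Indeed, the first condition is the nonvanishing of a discriminant, and it holds for constant weights. For the second, note that
\[
\det B=\prod_xd(x)-(-q)^k\prod_xb(x),\qquad \det(I-\Gamma)=1-q^{-k}\prod_xc(x).
\]

Let $\Sigma$ be the compact, possibly disconnected, Riemann surface of $\det(\rho-W_0(q))=0$. On each component choose meromorphic eigenvectors $e_t$ with one coordinate equal to $1$, extending our choice on the Perron branch. The functions $\lambda_t$ and $\Lambda_t$ and the identities \eqref{twoways} then extend to $\Sigma$. For a vector, let $\ord_p$ be the least order at $p$ of a coordinate. The coordinates of $e_t$ are ratios of minors of $\rho-W_t(q)$, so
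\[
\sum_{p\in\Sigma}|\ord_pe_t|\le C_3,
\]
where $C_3$ depends only on $k$ and $\ell$. Define
\[
\mathcal D(p)=\begin{cases}\ord_pq&\text{if }q(p)=\infty,\\ 0&\text{if }q(p)=0,\\ \ell^{-1}\max(0,\ord_p\rho)&\text{otherwise.}\end{cases}
\]
The two identities in \eqref{twoways} give
\begin{equation}\label{order}
\ord_p\Lambda\ge N\mathcal D(p)-|\ord_pe_t|-|\ord_pe_{t'}|.
\end{equation}

The points over $q=\infty$ contribute $-k$ to $\sum_p\mathcal D(p)$. The other points contribute at least $k$, because $\det W_0$ has $k\ell$ zeros in $\mathbb C\setminus\{0\}$. So $\sum_p\mathcal D(p)\ge0$, whereas $\sum_p\ord_p\Lambda=0$. Combined with \eqref{order}, this forces
\[
\sum_p|\ord_p\Lambda-N\mathcal D(p)|\le4C_3.
\]

Consequently, for all $t,t'\in\ell\Z$, the function $\Theta=\Lambda_{t+t'}/(\Lambda_t\Lambda_{t'})$ has degree at most some $D=D(k,\ell)$. On $\mathbb D$ it is therefore constant or takes each value at most $D$ times. By Hurwitz's theorem this alternative passes to limits of weights, so it holds without our temporary assumptions.

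Now $\Theta$ has no zeros in $\mathbb D$. The image of $\log\Theta$ contains no disc of radius $\pi(D+1)$, since otherwise a nonconstant $\Theta$ would take some value $D+1$ times. By Bloch's theorem, $(\log\Theta)'$ is bounded on a smaller disc, uniformly in $t$ and $t'$. In other words,
\[
|A_{t+t'}-A_t-A_{t'}|\le C,\qquad t,t'\in\ell\Z.
\]
It follows that $A_t/t$ converges uniformly to an analytic function $\beta'$, and that $A_t-t\beta'$ is bounded for $t\in\ell\Z$. By \eqref{almost} it is bounded for all $t$, and the proposition follows. \qed

\subsection{Proof of Proposition~\ref{prop:kappa}}

Since $\kappa$ is analytic, it suffices to show that $\kappa\ge0$ and $\kappa\not\equiv0$.

Start from the narrow wedge. For an interval $I=[\zeta,\zeta']\subset(\zeta_*,\infty)$, let $\langle\cdot\rangle_I$ denote the average over $I$, and put
\[
D_I(t)=|I|\max_n\big(X_t(n)-n\langle\alpha'\rangle_I-t\langle\beta'\rangle_I\big).
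\]
A path that enters column $n$ at height at most $X_t(n)$ hits $X_t$. A path that hits in column $n$ enters column $n+1$ at height at most $X_t(n)+1$. So Proposition~\ref{prop:waves} gives
\[
C^{-1}e^{D_I(t)}\le H_t(\phi_\zeta,\psi_{\zeta'})\le C(t+1)e^{D_I(t)}.
\]
The middle term has constant expectation. Hence, with $C$ depending on $I$,
\begin{equation}\label{DI}
\frac1{C(t+1)}\le\E\,e^{D_I(t)}\le C.
\end{equation}

Suppose that $\kappa<0$ on a compact interval $J$. Then $\beta'$ is a strictly concave function of $\alpha'$ on $J$. By Jensen's inequality, there is a short interval $I\subset J$ with $\langle\alpha'\rangle_I=\langle\alpha'\rangle_J$ and $\langle\beta'\rangle_I>\langle\beta'\rangle_J$. Thus $D_I(t)=\theta D_J(t)-\delta t$, with $\theta=|I|/|J|<1$ and $\delta>0$. This gives $\E\,e^{D_I(t)}\le C^\theta e^{-\delta t}$, contradicting \eqref{DI}. So $\kappa\ge0$.

Next fix $\zeta_1>\zeta_*$. Let $Y_t$ be the walk from $0$ whose successive transition matrices are the Doob transforms of $\tilde B_{0,0},\tilde B_{1,0},\dots$ by $\psi_{\zeta_1}$. Each step is $0$ or $1$, and both have probability at least $\epsilon$. The ratio $\psi_\zeta/\psi_{\zeta_1}$ at $(t,0,Y_t)$ is a martingale. So $\E\,e^{(\zeta-\zeta_1)Y_t}$ and $e^{t(\beta(\zeta)-\beta(\zeta_1))}$ agree up to a bounded factor. This shows that $0\le\beta'\le1$, and that
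\[
\epsilon e^{\zeta-\zeta_1}\le e^{\beta(\zeta)-\beta(\zeta_1)}\le\epsilon+(1-\epsilon)e^{\zeta-\zeta_1}\qquad\text{for all }\zeta>\zeta_1.
\]
No affine function $\beta$ satisfies both inequalities.

If $\kappa\equiv0$, then $v$ is constant and $\beta'=v\alpha'+\mathrm{const}$. As $\zeta\downarrow\zeta_*$, the entries of some $G_{0,n}$ diverge, so $\alpha\to\infty$ and $\alpha'$ is unbounded. Since $\beta'$ is bounded, $v=0$ and $\beta$ is affine, a contradiction. \qed

\subsection{Proof of Proposition~\ref{prop:two}}

Put $\delta(x)=a^{(-1)^x}$ and $\theta=a+a^{-1}$. The weights $(d,b,c)$ at times $0,1,2,3$ are
\[
(\delta,\delta,1),\qquad(\delta^{-1},\delta,1),\qquad(\delta^{-1},\delta,\delta^2),\qquad(\delta,\delta,\delta^2),
\]
after which they repeat. Let $D=\operatorname{diag}(a,a^{-1})$, and let $J$ exchange the two coordinates. Then $W_0=(I-J/q)^{-1}D(I+qJ)$, whose Perron root is
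\[
\rho=\frac{\theta+\sqrt{\theta^2+(q-q^{-1})^2}}{1-q^{-2}}.
\]
This gives the formula for $\alpha$.

We have $(q-q^{-1})W_0^{-1}=(I-J/q)DJ(I-J/q)$ and $(DJ)^2=I$. So for $t=0$ and $t'=4$,
\[
\mathsf R=(I-J/q)(I-D^2J/q)^2(I-J/q)=(q-q^{-1})^2W_0^{-2}.
\]
By \eqref{twoways}, $\Lambda_4=(q-q^{-1})^2\rho^2$, which gives the formula for $\beta$.

Now let $\eta=\coth\zeta\in(1,\infty)$ and $\gamma=1-4/\theta^2\in[0,1)$. Differentiation gives $\alpha'=1-g(\eta)$ and $v=\frac12(1-1/g'(\eta))$, where
\[
g(\eta)=\sqrt{\eta\Big(\eta-\frac{(1-\gamma)\eta}{\eta^2-\gamma}\Big)}.
\]
The function $\eta/(\eta^2-\gamma)$ has positive second derivative for $\eta>1$. So $g$ is the geometric mean of $\eta$ and a positive function with negative second derivative, and hence $g''<0$. Since $d\eta/d\zeta<0$, we conclude that $dv/d\zeta>0$, and therefore $\kappa>0$. \qed

As a check, at $\alpha'=0$ these formulas give $2v-1=-\frac12\sqrt{1+2a/(1+a^2)}$. This is the position of the solid-liquid boundary on the diagonal found in \cite{CJ}.

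\begin{thebibliography}{99}

\bibitem{Ass} T.~Assiotis. On some integrable models in inhomogeneous space. arXiv:2310.18055.

\bibitem{BB} T.~Berggren and A.~Borodin. Geometry of the doubly periodic Aztec dimer model. arXiv:2306.07482.

\bibitem{BN} T.~Berggren and M.~Nicoletti. Gaussian free field and discrete Gaussians in periodic dimer models. arXiv:2502.07241.

\bibitem{BLSZ} E.~Bisi, Y.~Liao, A.~Saenz and N.~Zygouras. Non-intersecting path constructions for TASEP with inhomogeneous rates and the KPZ fixed point. arXiv:2208.13580.

\bibitem{BF} A.~Borodin and P.~L. Ferrari. Random tilings and Markov chains for interlacing particles. arXiv:1506.03910.

\bibitem{BdT} C.~Boutillier and B.~de Tili\`ere. Fock's dimer model on the Aztec diamond. arXiv:2405.20284.

\bibitem{CDF} S.~Chhita, D.~Dauvergne and T.~Finn. The Airy line ensemble at the rough-smooth boundary. arXiv:2602.24063.

\bibitem{CD} S.~Chhita and M.~Duits. On the domino shuffle and matrix refactorizations. arXiv:2208.01344.

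\bibitem{CJ} S.~Chhita and K.~Johansson. Domino statistics of the two-periodic Aztec diamond. \emph{Adv. Math.} 294, 2016.

\bibitem{CT} S.~Chhita and F.~L. Toninelli. The domino shuffling algorithm and anisotropic KPZ stochastic growth. arXiv:1906.07231.

\bibitem{CH} I.~Corwin and A.~Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195, 2014.

\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229, 2022.

\bibitem{DV} D.~Dauvergne and B.~Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

\bibitem{DZ} D.~Dauvergne and L.~Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.

\bibitem{DK} M.~Duits and A.~B.~J. Kuijlaars. The two-periodic Aztec diamond and matrix valued orthogonal polynomials. \emph{J. Eur. Math. Soc.} 23, 2021.

\bibitem{EKLP} N.~Elkies, G.~Kuperberg, M.~Larsen and J.~Propp. Alternating-sign matrices and domino tilings, I and II. \emph{J. Algebraic Combin.} 1, 1992.

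\bibitem{EJS} E.~Emrah, C.~Janjigian and T.~Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285.

\bibitem{GK} A.~B. Goncharov and R.~Kenyon. Dimers and cluster integrable systems. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.

\bibitem{JPS} W.~Jockusch, J.~Propp and P.~Shor. Random domino tilings and the arctic circle theorem. arXiv:math/9801068.

\bibitem{Joh} K.~Johansson. The arctic circle boundary and the Airy process. \emph{Ann. Probab.} 33, 2005.

\bibitem{JM} K.~Johansson and S.~Mason. Airy process at a thin rough region between frozen and smooth. arXiv:2302.04663.

\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield. Dimers and amoebae. \emph{Ann. of Math.} 163, 2006.

\bibitem{KPS} A.~Knizel, L.~Petrov and A.~Saenz. Generalizations of TASEP in discrete and continuous inhomogeneous space. arXiv:1808.09855.

\bibitem{MQR} K.~Matetski, J.~Quastel and D.~Remenik. The KPZ fixed point. \emph{Acta Math.} 227, 2021.

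\bibitem{PNG} K.~Matetski, J.~Quastel and D.~Remenik. Polynuclear growth and the Toda lattice. arXiv:2209.02643.

\bibitem{MR} K.~Matetski and D.~Remenik. Exact solution of TASEP and variants with inhomogeneous speeds and memory lengths. arXiv:2301.13739.

\bibitem{NQR2} M.~Nica, J.~Quastel and D.~Remenik. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} 8, 2020.

\bibitem{NQR} M.~Nica, J.~Quastel and D.~Remenik. Solution of the Kolmogorov equation for TASEP. arXiv:1906.01692.

\bibitem{Nor} E.~Nordenstam. On the shuffling algorithm for domino tilings. arXiv:0802.2592.

\bibitem{Pro} J.~Propp. Generalized domino-shuffling. arXiv:math/0111034.

\bibitem{QR} J.~Quastel and D.~Remenik. KP governs random growth off a one dimensional substrate. arXiv:1908.10353.

\end{thebibliography}

\end{document}
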